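# The two-arms exponent of site percolation is at least min(d/2, 2)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For site percolation on $\mathbb Z^d$, the argument of Aizenman, Kesten and Newman shows that the two-arms exponent is at least $1/2$, and Cerf raised this bound to $(2d^2+3d-3)/(4d^2+5d-5)$. We prove that the exponent is at least $3/2$ in three dimensions and at least $2$ in every dimension $d\ge4$. We deduce that, at the critical point, with probability tending to one, at most one cluster joins a box of size $n$ to distance $n^{4d+4}$.

## 1. Introduction

Let the sites of $\mathbb Z^d$ be open independently with probability $p$, and let $\Lambda(n)=[-n,n]^d$. The event two-arms$(0,n)$ occurs if, in the configuration restricted to $\Lambda(n)$, two distinct open clusters contain a neighbor of $0$ and reach the boundary $\partial\Lambda(n)$. The uniqueness proof of Aizenman, Kesten and Newman [1], simplified by Gandolfi, Grimmett and Russo [7], bounds its probability by $\kappa\ln n/\sqrt n$. Cerf [5] proved that, at the critical point $p_c$, the exponent $1/2$ can be replaced by any number smaller than
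$$\frac{2d^2+3d-3}{4d^2+5d-5},$$
which is $12/23$ for $d=3$. A further small gain follows from the work of van den Berg and Don [2]. Hutchcroft [11] gave a version of the original bound in which the clusters are measured by their volume. Our first main result is the following.

**Theorem 1.1.** *Let $d\ge2$ and $p\in\,]0,1[$. We have*
$$\limsup_{n\to\infty}\frac1{\ln n}\ln P_p\big(\text{two-arms}(0,n)\big)\le-\min\Big(\frac d2,\,2\Big).$$

In three dimensions, the proof gives a constant $c$ such that, for $n$ large,
$$P_{p_c}\big(\text{two-arms}(0,n)\big)\le\frac{(\ln n)^c}{n^{3/2}}.$$
In two dimensions the result is not new: planar methods show that the exponent exceeds $1$ (see [4]), and it equals $5/4$ on the triangular lattice [13]. For bond percolation in high dimensions, it equals $4$ [12].

The central inequality of [5] bounds the two-arms probability at scale $R$, up to a logarithm, by $R^{-d/2}$ times the square root of the number of clusters crossing an annulus of size $R$. In high dimensions these clusters are numerous, so we cannot hope to control their number at every scale. Our second main result provides one scale at which they are few, and beyond which an arm is costly.

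**Theorem 1.2.** *Let $d\ge2$ and $p,a\in\,]0,1[$. There exists $c$ such that, for every large $n$, we can find an integer $R$, $1\le R\le n/12$, with the following property. If $\mathcal C$ is the collection of the open clusters in $\Lambda(3R)$ meeting both $\Lambda(R)$ and $\partial\Lambda(3R)$, then*
$$E_p(|\mathcal C|)\le(\ln n)^c,\qquad P_p\big(\Lambda(5R)\leftrightarrow\partial\Lambda(n)\big)\le(\ln n)^c\Big(\frac Rn\Big)^a.$$

Up to logarithms, the two-arms probability is then at most $R^{-d/2}(R/n)^{2a}$, and Theorem 1.1 follows whatever the value of $R$.

Our third result concerns the event two-arms$(\Lambda(n),n^\alpha)$ that two distinct open clusters in $\Lambda(n+n^\alpha)$ join $\Lambda(n)$ to the boundary. Cerf [5] showed that its probability tends to $0$ when $\alpha$ exceeds a threshold of order $4d^2$. We obtain a threshold linear in $d$.

**Theorem 1.3.** *Let $d\ge2$ and $\alpha>4d+4-4/d$. We have*
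$$\lim_{n\to\infty}P_{p_c}\big(\text{two-arms}(\Lambda(n),n^\alpha)\big)=0.$$

For $d=3$, the distance $n^{43}$ of [5] becomes $n^{15}$.

To prove Theorem 1.2, we consider the one-arm probability $\pi(r)$ and a scale $r$ which maximizes $r^a\pi(r)$. We show that every cluster somewhat longer than $r$ has more than $r^d\pi(r)$ sites, with overwhelming probability. There is room for only a few such clusters.

Several of our tools come from recent work on bond percolation. Sections 3 and 4 extend to sites the path inequality of Feng [6] and the three-point inequality of Gladkov [8], by adapting their proofs. Sections 6 and 7 follow a scheme of Guo, Li and Zeng [10] for critical bond percolation on $\mathbb Z^3$. The record scales, the second moment along a path, and the idea of moving a site along a path and along its mirror image are theirs. Their results, which rest on a companion paper in preparation, would yield the exponent $3/2$ for that model.

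We depart from [10] in two ways. First, they obtain a path meeting few clusters from Feng's renormalization at $p_c$. In Section 5 we obtain it from an extremal argument, valid for all $d$ and $p$. Second, they show that every scale is close to a record, which is false in high dimensions. We observe that the last record suffices for the two-arms event.

We believe that Theorem 1.2 holds for all $a<2$. This would give the exponent $\min(d/2,4)$, but we have not been able to prove it. The restriction $a<1$ arises because we use only $r$ sites on a path of diameter $r$.

Apart from the Harris and BK inequalities [9] and two estimates of [5], recalled where they are used, the proofs are self-contained.

## 2. Basic notation

We fix $d$ and $p$ and we write $P=P_p$. The sup norm of a site $x$ is $|x|$, and $\partial\Lambda(n)=\{x:|x|=n\}$. A path is open if all its sites, endpoints included, are open. We write $A\leftrightarrow B$ in $D$ if an open path inside $D$ joins $A$ to $B$. We set
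$$\pi(n)=P(0\leftrightarrow\partial\Lambda(n)),\qquad\phi(0)=1,\qquad\phi(k)=\pi(\lceil k/2\rceil-1)\quad(k\ge1).$$
Both functions are nonincreasing.

Given $h>0$, we color each site green with probability $1-e^{-h}$, independently of everything else, and we call $G$ the set of the green sites. If $K_D(A)$ is the union of the open clusters in $D$ which meet $A$, then
$$P(A\not\leftrightarrow G\text{ in }D)=E\big(e^{-h|K_D(A)|}\big).\tag{2.1}$$

**Lemma 2.1.** *Let $D$ be a box, let $x,y\in D$, and let $T$ be either a fixed set or the set $G$. With all connections taken in $D$, we have*
$$P(x\leftrightarrow y)\le\phi(|x-y|)^2,\qquad P(x\leftrightarrow y\leftrightarrow T)\le\big(P(x\leftrightarrow T)+P(y\leftrightarrow T)\big)\,\phi(|x-y|).$$

*Proof.* We may suppose that $x\ne y$. Let $k=\lceil|x-y|/2\rceil-1$. The boxes $x+\Lambda(k)$ and $y+\Lambda(k)$ are disjoint, which gives the first inequality.

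For the second, take an open self-avoiding path from $x$ to $y$, and an open path from $T$ stopped at its first site $z$ on the former. One of $x,y$ is at distance at least $k+1$ from $z$. If it is $x$, then the events $\{x\leftrightarrow x+\partial\Lambda(k)\}$ and $\{y\leftrightarrow T\}$ occur disjointly. The other case is symmetric, and the BK inequality concludes. ∎

## 3. The inequality of Feng for sites

Let $\mathcal P(m)$ be the set of the self-avoiding paths started at $0$ and stopped at their first visit to $\partial\Lambda(m)$. For $1\le m\le L$, we define
$$F(m,L,h)=\max_{\gamma\in\mathcal P(m)}P\big(\gamma\not\leftrightarrow G\text{ in }\Lambda(L)\big).$$
Here $\gamma$ is a fixed set of sites, which need not be open.

**Proposition 3.1.** *With $\delta=1/(2^{2d+3}+1)$, we have*
$$P\big(0\leftrightarrow\partial\Lambda(m),\ 0\not\leftrightarrow G\text{ in }\Lambda(L)\big)\le F(m,L,h)^\delta.$$

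We start with two lemmas on a finite graph $H$ whose vertices are open independently. A vertex is *frozen* if it is open with probability $1$. The other vertices are *free*, and their parameters lie in $]0,1[$. Let $S,A$ be disjoint sets of frozen vertices and let $T\subset A$. An open cluster is *counted* if it meets $S$ but not $A$. Let $b$ be the number of counted clusters, and set
$$\widehat E(f)=\frac{E(2^bf)}{E(2^b)},\qquad X=1_{\{T\not\leftrightarrow S\}}.$$

**Lemma 3.2.** *Let $Y$ be a set of vertices and let $k$ be the number of counted clusters meeting $Y$. Then*
$$\widehat E(X)\,\widehat E(1-2^{-k})\le\widehat E\big(X(1-2^{-k})\big).$$

*Proof.* We use the resampling argument of van den Berg, Häggström and Kahn [3]. Let $z\in\,]0,1[$. Each vertex of $S$ receives a red mark with probability $z$ and a blue mark with probability $z$, all independently. Let $U$ be the union of the open clusters containing a red mark or a vertex of $A$. Let $B$ be the union of those containing a blue mark. We condition on $U\cap B=\varnothing$.

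Given $U$, the set $B$ can be sampled as follows: delete $U$ and its neighbors, draw fresh states and blue marks, and take the clusters having a blue mark. Given $B$, the set $U$ is sampled in the same way, with red marks and $A$. Alternating the two steps defines a Markov chain for which the conditional law of $U$ is stationary. The chain converges to this law, because each blue step produces $B=\varnothing$ with probability at least $(1-z)^{|S|}$.

The output of each step is increasing in the fresh variables and decreasing in the deleted set. From a fixed start, the state of the chain is thus increasing in the variables of the red steps and decreasing in those of the blue steps. By the Harris inequality and a passage to the limit, decreasing functions of $U$ are positively correlated. Since $T\subset A$, the variable $X$ is a decreasing function of $U$. So is the conditional probability, given $U$, that $B$ meets $Y$. Hence $X$ and $1_{\{B\cap Y\ne\varnothing\}}$ are positively correlated.

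Given the states of the vertices, the event $U\cap B=\varnothing$ has probability
$$(1-z)^{|S|}\prod_{C\text{ counted}}\big(2-(1-z)^{|C\cap S|}\big).$$
As $z\to1$, the conditional law of the states therefore converges to the law associated to $\widehat E$. In this limit, the counted clusters belong to $B$ independently with probability $1/2$, so that $B$ meets $Y$ with probability $1-2^{-k}$. ∎

**Lemma 3.3.** *If the free vertices have degree at most $\Delta$, then $\widehat E(X)^\sigma\le E(X)$, where $\sigma=2^{\Delta+1}+1$.*

*Proof.* We use induction on the number of free vertices. Consider the vertices joined to $T$ by a path of frozen vertices. If none of them has a free neighbor, then $X$ is constant and there is nothing to prove. Otherwise let $v$ be such a neighbor, and let $f(t)$ be the value of $\widehat E(X)$ when $v$ has parameter $t$.

The induction hypothesis applies for $t=0$, where we delete $v$, and for $t=1$. Since $E(X)$ is affine in $t$, it suffices to show that $f^\sigma$ is convex on $[0,1]$.

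In the graph $H\setminus\{v\}$, let $k\le\Delta$ be the number of counted clusters containing a neighbor of $v$. Let $Z$ be the indicator that a neighbor of $v$ is connected to $S$. In this graph, we set
$$\mu=\widehat E(X),\qquad\nu=\widehat E(XZ),\qquad\eta=\widehat E(1-2^{-k}).$$
Opening $v$ replaces $b$ by $b-k$ and $X$ by $X(1-Z)$. Moreover $k=0$ when $Z=0$. Therefore
$$f(t)=\frac{\mu-t\nu}{1-t\eta}.$$
Lemma 3.2 gives $\eta\mu\le(1-2^{-\Delta})\nu$, whence $\nu-\eta\mu\ge2^{-\Delta}\eta\mu$. It follows that
$$(f^\sigma)''=\sigma f^{\sigma-2}\,\frac{(\nu-\eta\mu)\big((\sigma-1)(\nu-\eta\mu)-2\eta(\mu-t\nu)\big)}{(1-t\eta)^4}\ge0.\qquad∎$$

*Proof of Proposition 3.1.* We replace each site $v$ of $\Lambda(L)$ by a chain, that is, a path of $2d+1$ vertices which all have the state of $v$. The edges at $v$ are attached to distinct vertices of its chain. At an unused vertex of the chain of $0$, we attach a leaf $o$. We attach likewise a leaf to the chain of each site of $\partial\Lambda(m)$, and we call $A$ the set of these last leaves. All the leaves are open. The new graph has degrees at most three, and $o\leftrightarrow A$ if and only if $0\leftrightarrow\partial\Lambda(m)$.

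On this event, we build a random path $\Gamma$ from $o$ to $A$. At each step, it moves to a uniformly chosen neighbor from which an open path leads to $A$ while avoiding the vertices already visited.

Fix a possible value $\gamma^*=(x_0,\dots,x_l)$ of $\Gamma$. Let $H$ be the graph obtained by erasing the edges of $\gamma^*$, and let $S=\{x_0,\dots,x_{l-1}\}$. In $H$, the vertices of $S$ have degree at most one and $x_l$ is isolated. Suppose that $\gamma^*$ is open and has been followed up to $x_i$. Besides $x_{i+1}$, there is at most one other choice. It is available exactly when the cluster of $x_i$ in $H$ meets $A$ or contains some $x_j$ with $j>i$. The step is thus forced at exactly one vertex of each counted cluster, and nowhere else. Denoting by $\omega$ the configuration, we get
$$P(\Gamma=\gamma^*\mid\omega)=1_{\{\gamma^*\text{ open}\}}\,2^{b-|S|}.$$
We freeze the chains which meet $\gamma^*$, and we contract each other chain to a free vertex. Given $\Gamma=\gamma^*$, the free vertices follow the product law tilted by $2^b$.

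Now fix $G$, attach a frozen leaf to the chain of each green site, and call $T$ the set of these leaves. The free vertices have degree at most $2d+2$. Replacing $A$ by $A\cup T$ cannot increase $b$, and it leaves $b$ unchanged when $T\not\leftrightarrow S$. So it can only increase $\widehat E(X)$, and Lemma 3.3 yields
$$P\big(0\not\leftrightarrow G\text{ in }\Lambda(L)\,\big|\,\Gamma=\gamma^*,G\big)\le P(T\not\leftrightarrow S\text{ in }H\mid G)^\delta\le P\big(\gamma\not\leftrightarrow G\text{ in }\Lambda(L)\,\big|\,G\big)^\delta.$$
Here $\gamma\in\mathcal P(m)$ is a path extracted from the projection of $\gamma^*$. The last inequality holds because an open path from $G$ to $\gamma$ lifts to an open path from $T$ to $\gamma^*$, which runs in $H$ until it first meets $\gamma^*$. We average over $G$ with Jensen's inequality, and then we sum over $\gamma^*$. ∎

## 4. The inequality of Gladkov for sites

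**Proposition 4.1.** *Let $x,y,z$ be sites of a box $D$. With all connections taken in $D$, we have*
$$P(x\leftrightarrow y\leftrightarrow z)^2\le\frac{32}p\,P(x\leftrightarrow y)\,P(x\leftrightarrow z)\,P(y\leftrightarrow z).$$

*Proof.* We first recall the decision tree form of the BK inequality [8]. An algorithm reveals, one at a time, some bits of a finite independent family $\xi$. Let $\xi'$ agree with $\xi$ on the revealed bits and be resampled elsewhere. Let $\mathcal A,\mathcal B$ be increasing events. The probability that $\mathcal A$ occurs in $\xi$ and $\mathcal B$ occurs in $\xi'$, with witnesses sharing no revealed bit, is at most $P(\mathcal A)P(\mathcal B)$.

Indeed, there is equality if nothing is revealed. Suppose that one more bit, of parameter $q$, is revealed, and condition on all the other bits of both families. If the event depends on this bit, its probability is now $q$, and it was at least $q$ before. Otherwise it is now $0$, or it is $1$ and it was $1$ before. Thus revealing a bit cannot increase the probability.

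We may suppose that $x,y,z$ are distinct. We give each site two independent bits of parameter $q=1-\sqrt{1-p}$, the site being open if at least one of them equals $1$. An open site has both bits equal to $1$ with probability $q^2/p\ge p/4$.

We explore the cluster of $x$ by depth-first search, revealing both bits of each examined site, and we stop as soon as $y$ or $z$ is found open. Let $\mathcal E$ be the event that we stop at $y$. On $\mathcal E$, the stack of the search is an open path $x=x_0,\dots,x_l=y$. The revealed open sites outside the stack have no unrevealed neighbor. Hence, if $z\leftrightarrow x$, then $z$ is joined to some $x_i$ through unrevealed sites. By the Cauchy–Schwarz inequality,
$$P(\mathcal E,\ z\leftrightarrow x)^2\le P(x\leftrightarrow y)\,P(\mathcal E,\ z\leftrightarrow x\text{ in both }\xi\text{ and }\xi').$$
On the last event, let $i$ and $j$ be the smallest indices at which $z$ is so attached in $\xi$ and in $\xi'$. By symmetry, we lose at most a factor $2$ by requiring $i\le j$. We lose at most a further factor $4/p$ by requiring that both bits of $x_i$ equal $1$. Then $x\leftrightarrow z$ in $\xi$ through $x_0,\dots,x_i$, and $z\leftrightarrow y$ in $\xi'$ through $x_j,\dots,x_l$, with witnesses sharing no revealed bit. Therefore
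$$P(\mathcal E,\ z\leftrightarrow x)^2\le\frac8p\,P(x\leftrightarrow y)\,P(x\leftrightarrow z)\,P(y\leftrightarrow z).$$
The same bound holds with $y$ and $z$ exchanged. We add the two square roots. ∎

## 5. A path which meets few clusters

We tune $h$ so that every fixed path is only just very likely to be connected to $G$. By Proposition 3.1, all the long clusters then contain a green site. On the other hand, the worst path meets few green clusters, by the next lemma.

**Lemma 5.1.** *Let $A$ be a subset of a box $D$. The mean number of open clusters in $D$ meeting both $A$ and $G$ is at most $-\ln P(A\not\leftrightarrow G\text{ in }D)$.*

*Proof.* We enumerate $A=\{x_1,x_2,\dots\}$ and we set
$$K_i=K_D(\{x_1,\dots,x_{i-1}\}),\qquad\mathcal E_i=\{K_i\cap G=\varnothing\},\qquad\mathcal F_i=\{x_i\notin K_i,\ x_i\leftrightarrow G\text{ in }D\}.$$
The mean number in question is $\sum_iP(\mathcal F_i)$. Condition on $K_i$ and on the colors of its sites. The probability of $\mathcal F_i$ is then the probability that $x_i$ is connected to $G$ while avoiding $K_i$, its neighbors, and $x_1,\dots,x_{i-1}$. This is a decreasing function of $K_i$. By the Harris inequality, $P(\mathcal E_i\cap\mathcal F_i)\ge P(\mathcal E_i)P(\mathcal F_i)$. Since $\mathcal E_{i+1}=\mathcal E_i\setminus\mathcal F_i$, we obtain $P(\mathcal E_{i+1})\le P(\mathcal E_i)e^{-P(\mathcal F_i)}$. We multiply these inequalities. ∎

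**Proposition 5.2.** *For every large $m$, there exist an integer $L$ with $3m\le L\le m(\ln m)^2$ and sites $w_1,\dots,w_m\in\Lambda(m)$, the first coordinate of $w_i$ being $i$, such that*
$$\forall u>0\qquad\sum_{i=1}^mP(\mathcal B_i(u))\le3u(\ln m)^2.$$
*Here $\mathcal B_i(u)$ is the event that the cluster of $w_i$ in $\Lambda(L)$ meets $\partial\Lambda(2m)$ and contains fewer than $u$ of the sites $w_1,\dots,w_m$.*

*Proof.* Let $\lambda=(\ln m)^2$. By (2.1), the function $F(m,L,h)$ is continuous and strictly decreasing in $h$, nonincreasing in $L$, and
$$e^{-h|\Lambda(L)|}\le F(m,L,h)\le(1-p+pe^{-h})^m.$$
For $m$ large, there is thus a unique $h(L)$ such that $F(m,L,h(L))=e^{-\lambda}$. It is nonincreasing in $L$, and $1/|\Lambda(L)|\le h(L)\le1$. Since $2^\lambda$ exceeds every power of $m$, there exists $L\in\{3m,4m,\dots,\lfloor\lambda\rfloor m\}$ such that
$$h(L-m)\le2h(L).$$
Let $\gamma$ realize the maximum in $F(m,L,h(L))$. We color the sites with $h=h(L-m)$. By (2.1) and Jensen's inequality,
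$$P(\gamma\not\leftrightarrow G\text{ in }\Lambda(L))\ge e^{-2\lambda}.$$
By Lemma 5.1, on average at most $2\lambda$ clusters in $\Lambda(L)$ meet both $\gamma$ and $G$.

Suppose next that a cluster in $\Lambda(L)$ meets $\gamma$ and $\partial\Lambda(2m)$ but not $G$. It contains a site $x\in\Lambda(m)$ which is connected to $x+\partial\Lambda(m)$, but not to $G$ in $x+\Lambda(L-m)$. By Proposition 3.1, the mean number of such sites is at most $|\Lambda(m)|e^{-\delta\lambda}\le1$.

Altogether, on average at most $3\lambda$ clusters meet both $\gamma$ and $\partial\Lambda(2m)$. By symmetry, we may suppose that the last site of $\gamma$ has first coordinate $m$, and we choose the sites $w_i$ on $\gamma$. Each of these clusters accounts for fewer than $u$ of the events $\mathcal B_i(u)$. ∎

## 6. Connection probabilities at a record scale

We fix $a\in\,]0,1[$. As in [10], an integer $r\ge1$ is a *record* if
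$$\forall j\in\{1,\dots,r\}\qquad j^a\pi(j)\le r^a\pi(r).\tag{6.1}$$
In this section and the next, $r$ is a sufficiently large record. The letter $c$ denotes positive constants depending only on $d,p,a$, whose value may change. We set
$$s=\pi(r),\qquad\ell=\ln r,\qquad M=\lfloor r\ell^2\rfloor,\qquad\tau(v)=P(0\leftrightarrow v\text{ in }\Lambda(M)).$$
By (6.1), we have $sr^a\ge\pi(1)\ge p^2$ and
$$\phi(k)\le cs\Big(\frac r{k+1}\Big)^a\qquad(0\le k\le r).\tag{6.2}$$
Since $a<1$, it follows that, for $1\le i\le r$ and $J\subset\{1,\dots,r\}$,
$$\sum_{j\in J}\phi(|i-j|)\le csr^a|J|^{1-a}.\tag{6.3}$$
Our goal is to find, up to powers of $\ell$, about $r^d$ sites where $\tau$ is at least $s^2$. We begin with a single one.

**Lemma 6.1.** *There exists a site $v_0$ such that $r\ell^{-3/(1-a)}\le|v_0|\le r$ and $\tau(v_0)\ge s^2\ell^{-3}$.*

*Proof.* We apply Proposition 5.2 with $m=\lfloor r/3\rfloor$ and $u=ms/(6\ell^2)$. The probability that $w_i\leftrightarrow\partial\Lambda(2m)$ lies between $\pi(3m)\ge s$ and $\pi(m)\le4s$. Since $\sum_iP(\mathcal B_i(u))\le ms/2$, we get
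$$\sum_{i,j}P\big(w_j\leftrightarrow w_i\leftrightarrow\partial\Lambda(2m)\text{ in }\Lambda(L)\big)\ge u\,\frac{ms}2=\frac{m^2s^2}{12\ell^2}.$$
By Lemma 2.1 and (6.3), the pairs with $|i-j|\le r\ell^{-3/(1-a)}$ contribute at most $cr^2s^2\ell^{-3}$. Hence one of the other pairs is connected in $\Lambda(L)$ with probability at least $s^2\ell^{-3}$. For this pair we take $v_0=w_j-w_i$, and we note that $\Lambda(L)-w_i\subset\Lambda(M)$. ∎

For the rest of this section, $L$, $w_i$ and $\mathcal B_i$ are given by Proposition 5.2 at the smaller scale $m=\lfloor|v_0|/\ell^3\rfloor$. We have
$$m\ge r\ell^{-c},\qquad L\le|v_0|/\ell,\qquad\pi(L)\le s\ell^c.\tag{6.4}$$
For $\alpha>0$, we define
$$H_\alpha=\{v:\tau(v)\ge s^2\ell^{-\alpha}\}.$$
By a *symmetry* we mean a signed permutation of the coordinates.

**Lemma 6.2.** *For every $\alpha>0$, there exists $\beta>0$ such that the following holds at every large record. There is a set $I\subset\{1,\dots,m\}$, missing at most $m\ell^{-\alpha}$ indices, such that, for every $i\in I$, every symmetry $g$ and every $v\in H_\alpha\cap(v_0+\Lambda(4dm))$,*
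$$\big|\{j:v+g(w_j-w_i)\in H_\beta\}\big|\ge m\ell^{-\beta}.$$

*Proof.* We set
$$u=\frac{ms^2\ell^{-2\alpha-2}}{6\pi(L)},\qquad I=\Big\{i:\pi(L)\,P(\mathcal B_i(u))\le\tfrac12s^2\ell^{-\alpha}\Big\}.$$
By Proposition 5.2, at most $m\ell^{-\alpha}$ indices are outside $I$.

Fix $i,g,v$ as in the statement. Let $\psi(x)=v+g(x-w_i)$ and $v_j=\psi(w_j)$ for $1\le j\le m$. Let $\mathcal B$ be the image of the event $\mathcal B_i(u)$ under $\psi$. By (6.4), the box $\psi(\Lambda(L))$ is included in $\Lambda(M)$ and is disjoint from $\Lambda(2L)$. In particular, $\tau(v_j)\le\pi(L)^2$ for all $j$, including $v_i=v$. By independence,
$$P(0\leftrightarrow v,\ \mathcal B)\le\pi(L)\,P(\mathcal B)\le\tfrac12s^2\ell^{-\alpha}.$$
If $0\leftrightarrow v$ and $\mathcal B$ fails, then at least $u$ of the sites $v_j$ are connected to $v$ in $\psi(\Lambda(L))$. Therefore
$$\sum_{j=1}^mP\big(0\leftrightarrow v\leftrightarrow v_j\text{ in }\Lambda(M)\big)\ge\tfrac12us^2\ell^{-\alpha}.$$
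By Proposition 4.1 and Lemma 2.1, the $j$th term is at most $c\,\pi(L)\,\phi(|i-j|)\sqrt{\tau(v_j)}$. Using (6.4), we obtain
$$\sum_{j=1}^m\phi(|i-j|)\sqrt{\tau(v_j)}\ge rs^2\ell^{-3\alpha-c}.$$
Let $J=\{j:v_j\in H_\beta\}$. By (6.3), the same sum is at most
$$crs^2\ell^{-\beta/2}+rs^2\ell^c\,(|J|/r)^{1-a}.$$
For $\beta$ large, the first term is less than half of the lower bound. Thus $(|J|/r)^{1-a}\ge\ell^{-3\alpha-c}$, where $c$ does not depend on $\beta$. It remains to take $\beta\ge(3\alpha+c)/(1-a)$. ∎

**Proposition 6.3.** *There exists a set $V$ of diameter at most $r$ such that $|V|\ge r^d\ell^{-c}$ and $\tau(v)\ge s^2\ell^{-c}$ for all $v\in V$.*

*Proof.* Let $e_1,\dots,e_d$ be the canonical basis. For $0\le k\le d$, we build a constant $\alpha_k$ and a set
$$V_k\subset H_{\alpha_k}\cap(v_0+\Lambda(4km)),\qquad|V_k|\ge m^k\ell^{-\alpha_k},$$
whose sites all have the same coordinates of index larger than $k$. We start with $V_0=\{v_0\}$ and $\alpha_0=3$.

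Suppose that $V_k$ is built, with $k<d$. Let $g$ exchange the coordinates $1$ and $k+1$. Let $g'$ be $g$ followed by the change of sign of the coordinate $k+1$. Then
$$gw_j-g'w_j=2j\,e_{k+1}.$$
Lemma 6.2 applied to $\alpha_k$ gives $\beta$ and $I$. Applied to $\beta+1$, it gives $\beta'$ and $I'$. We fix $i\in I$. For each $v\in V_k$, at least $m\ell^{-\beta}/2$ indices $j\in I'$ satisfy $v+g(w_j-w_i)\in H_\beta$. For each such pair $(v,j)$, there are at least $m\ell^{-\beta'}$ indices $t$ such that
$$v+g(w_j-w_i)+g'(w_t-w_j)=v+2j\,e_{k+1}+(g'w_t-gw_i)$$
belongs to $H_{\beta'}$. Hence some value of $t$ works for at least $|V_k|\,m\ell^{-\beta-\beta'}/2$ pairs $(v,j)$. For this $t$, distinct pairs give distinct sites, and these sites have the same coordinates of index larger than $k+1$. They form $V_{k+1}$, with $\alpha_{k+1}=\alpha_k+\beta+\beta'+1$.

We take finally $V=V_d$. ∎

## 7. The volume of the long clusters

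We now color the sites with $h=1/(sr^d)$, which is less than $1$ for $r$ large.

**Lemma 7.1.** *For every $\gamma\in\mathcal P(r)$, we have $P(\gamma\leftrightarrow G\text{ in }\Lambda(2M))\ge\ell^{-c}$.*

*Proof.* Let $X$ be the number of green sites of $V$ connected to $0$ in $\Lambda(M)$. By Proposition 6.3, $E(X)\ge s\ell^{-c}$. By Lemma 2.1 with $T=\{0\}$, and by (6.2),
$$E(X^2)\le E(X)\Big(1+2h\sum_{x\in\Lambda(r)}\phi(|x|)\Big)\le cE(X).$$
The second moment inequality yields
$$P(0\leftrightarrow G\text{ in }\Lambda(M))\ge s\ell^{-c}.$$
Next we choose sites $x_1,\dots,x_r$ on $\gamma$ with $|x_i|=i$. Let $Y$ be the number of those connected to $G$ in $\Lambda(2M)$. We have just seen that $E(Y)\ge rs\ell^{-c}$. To bound $E(Y^2)$, we use Lemma 2.1 when $x_i$ and $x_j$ are in the same cluster. When they are not, we use the BK inequality for the states and the colors. With (6.3), this gives
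$$E(Y^2)\le E(Y)^2+crs\,E(Y).$$
Hence $P(Y>0)\ge E(Y)/(E(Y)+crs)\ge\ell^{-c}$. ∎

**Proposition 7.2.** *There exist $r_0$ and $c_0$ such that, for every record $r\ge r_0$ and every $R\ge1$,*
$$P\big(0\leftrightarrow\partial\Lambda(R),\ |K_{\Lambda(R)}(0)|\le r^d\pi(r)\big)\le\exp\Big(2-\frac R{r(\ln r)^{c_0}}\Big).$$

*Proof.* Let $\gamma\in\mathcal P(R)$. For $0\le k<\lfloor R/(5M)\rfloor$, let $z_k$ be its first site on $\partial\Lambda(5Mk)$. The boxes $z_k+\Lambda(2M)$ are disjoint and included in $\Lambda(R)$. From each $z_k$, the path $\gamma$ continues to $z_k+\partial\Lambda(r)$. By Lemma 7.1 and independence,
$$F(R,R,h)\le\exp\big(-\ell^{-c}\lfloor R/(5M)\rfloor\big).$$
A cluster having at most $1/h$ sites avoids $G$ with probability at least $1/e$. By Proposition 3.1, the probability in the statement is therefore at most $e\,F(R,R,h)^\delta$. ∎

## 8. Proofs of Theorems 1.2 and 1.1

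*Proof of Theorem 1.2.* Let $n$ be large and let $N=\lfloor n/(\ln n)^{c_0+3}\rfloor$. Let $r$ maximize $j^a\pi(j)$ over $1\le j\le N$. Then $r$ is a record and, with $s=\pi(r)$,
$$\pi(N)\le s\,(r/N)^a.\tag{8.1}$$
We set $R=\lceil r(\ln n)^{c_0+2}\rceil$, so that $R\le n/12$.

We call a site $x$ *thin* if its cluster in $x+\Lambda(R)$ reaches the boundary of this box and has at most $sr^d$ sites. If $r\ge r_0$, a given site is thin with probability at most $n^{-3d}$, by Proposition 7.2. If $r<r_0$, no site is thin, since $R>r_0^d$. In both cases, $\Lambda(5R)$ contains a thin site with probability at most $n^{-2d}$.

Suppose that it contains none. Each cluster of $\mathcal C$ then has more than $sr^d$ sites in $\Lambda(2R)$, and each of these sites is connected to distance $R$. Since $\pi(R)\le s$, we get
$$E(|\mathcal C|)\le\frac{|\Lambda(2R)|\,\pi(R)}{sr^d}+|\Lambda(R)|\,n^{-2d}\le(\ln n)^c.$$
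Similarly, if $\Lambda(5R)$ has no thin site and is connected to $\partial\Lambda(n)$, then more than $sr^d$ sites of $\Lambda(6R)$ are connected to distance $n-6R\ge N$. By Markov's inequality and (8.1),
$$P\big(\Lambda(5R)\leftrightarrow\partial\Lambda(n)\big)\le\frac{|\Lambda(6R)|\,\pi(N)}{sr^d}+n^{-2d}\le(\ln n)^c\Big(\frac Rn\Big)^a.\qquad∎$$

*Proof of Theorem 1.1.* Let $R$ be given by Theorem 1.2. The central inequality [5, Lemma 5.2] is valid for all $p\in\,]0,1[$. For the boxes $\Lambda(R)\subset\Lambda(3R)$, it reads
$$P\big(\text{two-arms}(0,4R)\big)\le\frac{2d\ln R}{\sqrt{|\Lambda(R)|}}\,E\big(\sqrt{|\mathcal C|}\big)+\frac{4d\,|\Lambda(R)|^2}{p(1-p)}\,e^{-2p^2(1-p)^2(\ln R)^2}.$$
The right-hand side is at most $(\ln n)^cR^{-d/2}$.

If two-arms$(0,n)$ occurs, then so does two-arms$(0,4R)$, and two disjoint open paths join $\Lambda(5R)$ to $\partial\Lambda(n)$ outside $\Lambda(4R)$. By independence and the BK inequality,
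$$P\big(\text{two-arms}(0,n)\big)\le(\ln n)^c\,R^{-d/2}\Big(\frac Rn\Big)^{2a}\le\frac{(\ln n)^c}{n^{\min(d/2,\,2a)}}.\tag{8.2}$$
Since $a<1$ is arbitrary, the theorem follows. For $d=3$, the choice $a=3/4$ gives the estimate announced in the Introduction. ∎

## 9. Proof of Theorem 1.3

We work at $p=p_c$. Let $N=\lfloor n^\alpha\rfloor-n$, and let $\varepsilon_n$ be the probability of two-arms$(\Lambda(n),n^\alpha)$. Corollary 7.3 and Lemma 6.1 of [5] together state that
$$\varepsilon_n\le c\,n^{2d^2+2d-2}\,P\big(\text{two-arms}(0,N)\big).\tag{9.1}$$
We fix $\alpha'$ such that $4d+4-4/d<\alpha'<\alpha$. Let $R$ be the scale associated to $N$ by Theorem 1.2, with $a=1/2$. There are three cases.

- If $R\ge n^{\alpha'}$, then (9.1) and the first inequality of (8.2) give $\varepsilon_n\le(\ln N)^c\,n^{2d^2+2d-2-\alpha'd/2}$. The exponent of $n$ is negative.
- If $n\le R<n^{\alpha'}$, the event implies that $\Lambda(5R)\leftrightarrow\partial\Lambda(N)$. Thus $\varepsilon_n\le(\ln N)^c(n^{\alpha'}/N)^{1/2}$.
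- If $R<n$, then $\varepsilon_n\le|\Lambda(n)|\,\pi(N)\le|\Lambda(n)|\,(\ln N)^c(n/N)^{1/2}$, and $(\alpha-1)/2>d$.

Each of the three bounds tends to $0$ as $n\to\infty$. ∎
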